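\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath,mathrsfs,hyperref}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{enumitem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\alt}{\operatorname{Alt}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\sub}{\operatorname{Sub}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\comm}{\operatorname{Comm}}
\newcommand{\nor}{\mathrm{N}_G}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{question}[defin]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lem}[defin]{Lemma}

\begin{document}

\title[Kazhdan groups without IRS's or URS's]{Non-discrete Kazhdan groups without invariant random or uniformly recurrent subgroups}
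\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We produce a continuum of non-discrete, topologically simple locally compact groups that have Kazhdan's property (T), and whose invariant random subgroups and uniformly recurrent subgroups are all trivial. In particular these Kazhdan groups contain no lattice.
\end{abstract}

\maketitle

\section{Introduction}

A second countable locally compact group $G$ acts by conjugation on the compact space $\sub(G)$ of its closed subgroups. An invariant probability measure for this action is an \emph{invariant random subgroup} (IRS) \cite{AGV}, and a minimal closed invariant subset is a \emph{uniformly recurrent subgroup} (URS) \cite{GW}. An IRS or a URS is \emph{trivial} if it is supported on the two points $\{1\}$ and $G$. All IRS's of $G$ are trivial exactly when all its non-trivial ergodic probability measure preserving actions are essentially free \cite{7s}. All its URS's are trivial exactly when all its non-trivial minimal actions on compact spaces are topologically free \cite{MBT}.

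Le Boudec and Matte Bon \cite{LBMB} gave the first non-discrete groups with these two properties. Their groups are increasing unions of proper open subgroups, and they asked for compactly generated examples. Such an example must lie in the class $\mathscr{S}$ of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. Zheng \cite{Zheng} then proved that the Neretin groups, which belong to $\mathscr{S}$ and were known to contain no lattice \cite{BCGM}, have only trivial IRS's. They do have a non-trivial URS.

Property (T) is much stronger than compact generation, and Kazhdan groups in $\mathscr{S}$ have been scarce. The ones we know of are simple algebraic groups over local fields and certain complete Kac--Moody groups \cite{DJ}. All of them act on locally finite buildings and have non-trivial URS's (see the introduction of \cite{CLM}). On the other side, the Neretin groups act on CAT(0) cube complexes without a fixed point \cite{GLU}, so they are not Kazhdan. This leads to two questions. The first is a problem of Caprace and Monod \cite[\S 5]{CM}.

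\begin{question}\label{q-T}
Does $\mathscr{S}$ contain Kazhdan groups other than algebraic and Kac--Moody groups?
\end{question}

\begin{question}\label{q-free}
Can a non-discrete Kazhdan group have only trivial IRS's and URS's? Can a Kazhdan group in $\mathscr{S}$ even fail to contain a lattice?
\end{question}

For discrete groups, Caprace and Thom recently found finitely presented infinite Kazhdan groups with only trivial IRS's among Kac--Moody lattices \cite{CT}. In this article we answer Questions \ref{q-T} and \ref{q-free} positively.

\subsection*{Groups of rewritings}

A closed subgroup $H\le G$ is \emph{confined} if some compact subset of $G\setminus\{1\}$ meets every conjugate of $H$. Every URS other than $\{\{1\}\}$ consists of confined subgroups.

\begin{thm}\label{thm-intro}
For every countable group $\Lambda$ there is a second countable, totally disconnected locally compact group $G$, containing $\Lambda$ as a discrete subgroup and the free pro-$2$ group of countably infinite rank as an open subgroup, such that:
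\begin{enumerate}[label=(\roman*)]
\item\label{i-T} $G$ has property (T);
\item\label{i-irs} every IRS of $G$ is a convex combination of $\delta_{\{1\}}$ and $\delta_G$;
\item\label{i-urs} no proper closed subgroup of $G$ is confined, so $G$ has only trivial URS's.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-intro}
These groups belong to $\mathscr{S}$ and fall into $2^{\aleph_0}$ isomorphism classes. They have no proper closed subgroup that is cocompact, of finite covolume, or co-amenable.
\end{cor}

Statements \ref{i-irs} and \ref{i-urs} cover the compactly generated case of both questions of \cite{LBMB}. The main point of the theorem is that they hold together with \ref{i-T}.

The group $G$ is a completion of a countable group $\Gamma$ of bijections of a free group $F$ of infinite rank. Most generators of $\Gamma$ are automorphisms of $F$. The last one reads a word from left to right and permutes some of its letters, but only after a fixed letter has been seen an odd number of times. This generator prevents $G$ from having a compact open normal subgroup. The idea of looking for simple groups inside commensurators of free pro-$p$ groups is developed, in finite rank, by Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel \cite{BELRVW}.

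\subsection*{About property (T)}

We prove that $\Gamma$ itself is Kazhdan. Let $P$ be the projection onto the vectors fixed by a large group $\Pi\le\Gamma$ of permutations of the letters. If $\gamma$ involves only part of the letters, then $(P\gamma P)^n=P\gamma_1\cdots\gamma_nP$, where the $\gamma_i$ are copies of $\gamma$ on disjoint sets of letters. This is a form of Olshanski's multiplicativity theorem \cite{Olsh}. It reduces the problem to moving an almost invariant vector by products of \emph{commuting} elements, uniformly in $n$. For automorphisms we do this by infinite repetition, as in Mather's trick \cite{Mather}. The last generator cannot be repeated infinitely often, but its copies lie in an abelian group of tensors, where a spectral argument in the manner of \cite{Shalom} applies.

For \ref{i-irs} and \ref{i-urs} we follow \cite{LBMB} in working modulo small compact open subgroups. We combine this with double commutator arguments of the kind used in \cite{Zheng,LBMB-comm}, and with counting in alternating groups as in \cite{BCGM,Zheng}.

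Caprace and Monod also ask whether a group in $\mathscr{S}$ with non-trivial centraliser lattice can be Kazhdan. Our groups have trivial centraliser lattice and do not settle this.

\subsection*{Organization}

Section \ref{s:prelim} fixes notation. Section \ref{s:tools} contains general lemmas on unitary representations and on subgroups. In Section \ref{s:groups} we define $\Gamma$ and $G$ and prove property (T). Section \ref{s:free} deals with IRS's and confined subgroups.

\section{Preliminaries}\label{s:prelim}

If $W\le G$ is compact open and $H\le G$ is closed, we set
\[H_W=(H\cap\nor(W))\,W=\{g\in\nor(W)\colon H\cap gW\neq\varnothing\}.\]
The map $H\mapsto H_W$ is $\nor(W)$-equivariant, and each condition $H\cap gW\ne\varnothing$ is clopen in $\sub(G)$. For a set $\Omega$, we write $\sym(\Omega)$ and $\alt(\Omega)$ for the groups of \emph{finitely supported} permutations and even permutations.

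We refer to \cite{BHV} for property (T). It implies compact generation, and it passes to the target of a homomorphism with dense image. If a discrete group $K$ has (T) and $\Sigma$ is a finite generating set, there is $\kappa$ such that $\sup_{k\in K}\|k\xi-\xi\|\le\kappa\max_{s\in\Sigma}\|s\xi-\xi\|$ for every vector $\xi$ in every unitary representation. Every countable group embeds in a quotient of any given non-elementary hyperbolic group \cite{SQ}. Hence every countable group embeds in a finitely generated Kazhdan group.

Let $I=\N\times\N$. Its elements are called \emph{letters}, and $\{n\}\times\N$ is the $n$-th \emph{row}. Let $F=F(I)$ be the free group on $I$. Let $U$ be the completion of $F$ with respect to the normal subgroups of $2$-power index that contain all but finitely many letters. Thus $U$ is the free pro-$2$ group on $I$, and the letters converge to $1$. The set $S=I\cup I^{-1}\cup\{1\}$ is countable and compact in $U$, and so are its powers $S^n$. For $b\in I$, let $\chi_b\colon U\to\Ftwo$ be the homomorphism that counts occurrences of $b$. We use the following standard facts (see \cite{RZ} and \cite[I.1.5]{Serre}).

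\begin{itemize}
\item Centralisers of non-trivial elements of $U$ are procyclic. Every proper closed subgroup of $U$ lies in an open subgroup of index $2$.
\item An open subgroup $W\le U$ is free pro-$2$ on any Schreier basis of $W\cap F$.
\item Every continuous function $U\to\Ftwo$ is a finite sum of \emph{Magnus coefficients} $m_{a_1\cdots a_n}$. Here $m_{a_1\cdots a_n}(u)$ is the coefficient of $X_{a_1}\cdots X_{a_n}$ in the image of $u$ under $a\mapsto 1+X_a$.
\end{itemize}

Let $\comm(U)$ be the group of isomorphisms between open subgroups of $U$, two of them being identified if they agree on an open subgroup. Since no non-trivial element of $U$ has open centraliser, $U$ embeds in $\comm(U)$ by inner automorphisms, and $\comm(U)$ is a locally compact group in which $U$ is open \cite{BEW}. If $h$ is the class of $\gamma\colon W\to W'$, then $hwh^{-1}=\gamma(w)$ for all $w\in W$.

\section{General tools}\label{s:tools}

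\subsection{Computable permutations and unitary representations}

\begin{defin}
A \emph{block} is a computable subset of $I$ (or of $\N$) that is infinite and has infinite complement. Two blocks are \emph{apart} if they are disjoint and their union is a block. We denote by $\Pi$ the group of computable permutations of $I$, and by $\Pi_B$ the subgroup of those supported in $B$. A \emph{block involution} is an involution in $\Pi$ whose support is a block.
\end{defin}

Computability serves only to make $\Pi$ countable while keeping the following property: every computable bijection between two blocks extends to an element of $\Pi$. For instance, two block involutions that fix a finite set pointwise are conjugate by an element of $\Pi$ that also fixes it pointwise.

In this subsection $\Pi$ acts unitarily on a Hilbert space, and $P$ is the orthogonal projection onto the $\Pi$-fixed vectors.

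\begin{lem}\label{l-average}
Let $B$ be a block and let $\eta$ be fixed by $\Pi_{I\setminus B}$. Let $\sigma_1,\sigma_2,\ldots\in\Pi$ be such that the sets $\sigma_iB$ are pairwise disjoint and lie in a common block. Then $\frac1n\sum_{i\le n}\sigma_i\eta$ converges to $P\eta$.
\end{lem}

\begin{proof}
The vector $\sigma\eta$ depends only on $\sigma|_B$. The group $\Pi$ is transitive on the pairs $(\sigma|_B,\sigma'|_B)$ such that $\sigma B$ and $\sigma'B$ are apart. So $\langle\sigma\eta,\sigma'\eta\rangle$ takes the same value $\kappa$ on all these pairs. It follows that the averages form a Cauchy sequence, whose limit has squared norm $\kappa$.

If two sequences as in the statement lie in disjoint blocks, their limits have inner product $\kappa$, and hence are equal. For any two blocks we can find disjoint blocks inside their respective complements, and every block contains such a sequence. So the limit does not depend on the sequence. It is therefore fixed by $\Pi$, and equals $P\eta$.
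\end{proof}

\begin{lem}\label{l-two-blocks}
There are blocks $B_1,B_2$ such that for every vector $\xi$ in every unitary representation of $\Pi$,
\[\|\xi-P\xi\|\le 2\sup\{\|\sigma\xi-\xi\|\colon\sigma\in\Pi_{B_1}\cup\Pi_{B_2}\}.\]
In particular $\Pi_{B_1}$ and $\Pi_{B_2}$ generate $\Pi$.
\end{lem}

\begin{proof}
Choose blocks $B\subset B_2$ with $B_2\setminus B$ infinite, and let $B_1=I\setminus B$. Denote the supremum by $\varepsilon$. The projection $\eta$ of $\xi$ onto the $\Pi_{B_1}$-fixed vectors lies in the closed convex hull of $\Pi_{B_1}\xi$, so $\|\eta-\xi\|\le\varepsilon$. Choose $\sigma_i\in\Pi_{B_2}$ with the $\sigma_iB$ pairwise disjoint. Then $\|\sigma_i\eta-\xi\|\le2\varepsilon$, and Lemma \ref{l-average} gives $\|P\eta-\xi\|\le2\varepsilon$. This proves the inequality. For the last assertion, apply it to $\ell^2(\Pi/\langle\Pi_{B_1},\Pi_{B_2}\rangle)$.
\end{proof}

Suppose now that the representation extends to a group $\Gamma\ge\Pi$. We say that $\gamma\in\Gamma$ is \emph{carried} by the block $B$ if it commutes with $\Pi_{I\setminus B}$. We write $T_\gamma=P\gamma P$. Note that $T_{\sigma\gamma\sigma^{-1}}=T_\gamma$ for $\sigma\in\Pi$. Note also that $T_\gamma\xi=\xi$ if and only if $\xi$ is fixed by both $\Pi$ and $\gamma$.

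\begin{lem}\label{l-mult}
If $\gamma,\gamma'$ are carried by blocks $B,B'$ that are apart, then $T_{\gamma\gamma'}=T_\gamma T_{\gamma'}$.
\end{lem}

\begin{proof}
Let $\xi,\xi'$ be fixed by $\Pi$. Then $\eta=\gamma^{-1}\xi$ is fixed by $\Pi_{I\setminus B}$, and $\eta'=\gamma'\xi'$ is fixed by $\Pi_{I\setminus B'}$. Choose $\sigma_i\in\Pi_{I\setminus B'}$ with the $\sigma_iB$ pairwise disjoint. We have $\langle\eta',\eta\rangle=\langle\eta',\sigma_i\eta\rangle$ for all $i$, so $\langle\eta',\eta\rangle=\langle\eta',P\eta\rangle$ by Lemma \ref{l-average}. This says that $\langle\gamma\gamma'\xi',\xi\rangle=\langle\gamma P\gamma'\xi',\xi\rangle$.
\end{proof}

\subsection{Subgroups containing alternating groups}

In the next two lemmas $G$ is a second countable locally compact group and $W$ is a compact open subgroup. When a group is given with a homomorphism to $\nor(W)$, we identify its elements with their images.

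\begin{lem}\label{l-count}
For every $k$ there is $m(k)\ge3$ such that the following holds for all $m\ge m(k)$. Let $A=\alt(m)\to\nor(W)$ be a homomorphism. Let $h\in G$ be such that $h^{-1}Ah$ normalises $W$ and commutes with $A$ modulo $W$. If a closed subgroup $H$ meets $aha^{-1}W$ for at least $|A|/k$ elements $a\in A$, then $A\subset H_W$.
\end{lem}

\begin{proof}
The group $A$ has at most $2^{m+1}$ conjugacy classes. We take $m$ so large that $m>\max(k,4)$ and $|A|>k^22^{m+1}$. Let $E$ be the set of elements $a$ in the statement, and consider the subgroup
\[D=\{(y,z)\in A\times A\colon y\cdot h^{-1}zh\in H_W\}.\]
For $a,b\in E$, the group $H$ meets $(aha^{-1}W)^{-1}(bhb^{-1}W)=Wa\cdot h^{-1}(a^{-1}b)h\cdot b^{-1}W$. So $(ab^{-1},a^{-1}b)\in D$. The first projection of $D$ thus has index at most $k<m$, and is all of $A$. Hence $D_0=\{y\colon(y,1)\in D\}$ is normal in the simple group $A$.

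Suppose that $D_0$ is trivial. Then for $a,b\in E$ the element $z=a^{-1}b$ determines $ab^{-1}=az^{-1}a^{-1}$. So each $z$ comes from at most $|C_A(z)|$ pairs, and $|E|^2\le\sum_z|C_A(z)|\le2^{m+1}|A|$. This contradicts the choice of $m$. Therefore $D_0=A$.
\end{proof}

\begin{lem}\label{l-exchange}
Let $\Omega$ be countable, let $\Omega_1\subset\Omega$ be infinite, and let $\sym(\Omega)\to\nor(W)$ be a homomorphism. For every IRS of $G$, almost every $H$ with $\alt(\Omega_1)\subset H_W$ satisfies $\alt(\Omega)\subset H_W$.
\end{lem}

\begin{proof}
Fix $j\in\Omega\setminus\Omega_1$ and let $\Omega_2=\Omega_1\cup\{j\}$. Consider the event that $H_W$ contains $\alt(\Omega_1)$ but not $\alt(\Omega_2)$. Its translates by the transpositions $(i\,j)$, $i\in\Omega_1$, are pairwise disjoint, because two distinct point stabilisers generate $\alt(\Omega_2)$. So this event is null. The groups $\alt(\Omega_1\cup\{j\})$ generate $\alt(\Omega)$.
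\end{proof}

\begin{lem}\label{l-nielsen}
Let $s\ge1$, let $\Omega$ be a finite set with $|\Omega|\ge10s+10$, and let $L\le\aut(F(\Omega))$. Suppose that every conjugate of $L$ contains $\alt(\Omega\setminus\Delta)$ for some set $\Delta$ with $|\Delta|\le s$. Then $L$ contains $\alt(\Omega)$.
\end{lem}

\begin{proof}
If $a\in\Omega$ and $w$ is a word in the other letters, let $\rho(a,w)$ and $\lambda(a,w)$ be the automorphisms $a\mapsto aw$ and $a\mapsto wa$. We have $\rho(a,w)\rho(a,w')=\rho(a,ww')$. If $\varphi$ fixes $a$ and preserves $F(\Omega\setminus\{a\})$, then $\varphi\rho(a,w)\varphi^{-1}=\rho(a,\varphi(w))$. Let $\Delta$ be a set as in the statement for $L$ itself.

\emph{Step 1: $L$ contains $\rho(a,b)$ and $\lambda(a,b)$ for all distinct $a,b\notin\Delta$.} Choose $2s+1$ disjoint pairs $\{x_i,y_i\}$, and let $\theta=\prod\rho(y_i,x_i)$. Then $L$ contains $\theta\alt(\Omega\setminus\Delta')\theta^{-1}$ for some $\Delta'$ with $|\Delta'|\le s$. Pick a pair $(x,y)=(x_i,y_i)$ and two unpaired letters $z,z'$, all outside $\Delta\cup\Delta'$. For every $3$-cycle $\sigma$ on these four letters, $L$ contains
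\[\theta\sigma\theta^{-1}\sigma^{-1}=\rho(y,x)\rho(\sigma y,\sigma x)^{-1}.\]
Take $\sigma=(x\,z\,z')$ and $\sigma=(y\,z\,z')$, and conjugate by $\alt(\Omega\setminus\Delta)$. We find that $L$ contains $\rho(a,bc^{-1})$ and $\delta=\rho(c,e)\rho(f,e)^{-1}$ for all distinct $a,b,c,e,f\notin\Delta$. So it contains
\[\rho(a,be^{-1})^{-1}\cdot\delta\rho(a,bc^{-1})\delta^{-1}=\rho(a,c^{-1}).\]
The argument for $\lambda$ is the mirror image. Note that Step 1 applies to every conjugate of $L$.

Now let $x\in\Delta$, and choose distinct letters $y_0,\ldots,y_s\notin\Delta$. By Step 1, for every automorphism $\theta$ there are an index $i$ and a letter $z\notin\Delta\cup\{y_0,\ldots,y_s\}$ such that $\theta^{-1}L\theta$ contains $\rho(z,y_i)$ and $\rho(y_i,z)$.

\emph{Step 2: $L$ contains $\rho(z,x)$ for all $z\notin\Delta$.} Take $\theta=\prod_j\rho(y_j,x)$. Then $L$ contains $\theta\rho(z,y_i)\theta^{-1}=\rho(z,y_ix)$, and hence $\rho(z,x)$. Conjugating by $\alt(\Omega\setminus\Delta)$ gives every $z\notin\Delta$.

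\emph{Step 3: $L$ contains $\rho(x,z)$ for all $z\notin\Delta$.} Take $\theta=\rho(x,y_0\cdots y_s)$, and set $\varphi=\rho(y_i,z)$ and $u=y_0\cdots y_i$. Then $L$ contains $\theta\varphi\theta^{-1}\varphi^{-1}=\rho(x,uz^{-1}u^{-1})$. By Step 1 it contains the automorphism $z\mapsto u^{-1}zu$, and hence $\rho(x,z^{-1})$. We conclude as in Step 2.

For any distinct $a,b\in\Omega$ and any $z\notin\Delta\cup\{a,b\}$ we now get
\[\rho(a,b)=\rho(a,z)^{-1}\rho(z,b)\rho(a,z)\rho(z,b)^{-1}\in L.\]
The same holds for all conjugates of $L$, so $L$ contains the normal closure of $\rho(a,b)$. This is the subgroup of automorphisms of determinant $1$, which contains $\alt(\Omega)$.
\end{proof}

\section{Groups of rewritings}\label{s:groups}

\subsection{The countable group}

\begin{defin}
A \emph{rewriting} is a homeomorphism $\gamma$ of $U$ that fixes $1$, preserves $F$, and satisfies:
\begin{enumerate}[label=(R\arabic*)]
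\item\label{R1} there is an open subgroup $W\le U$ with $\gamma(wz)=\gamma(w)\gamma(z)$ for all $w\in W$ and $z\in U$;
\item\label{R2} there is $\ell$ with $\gamma^{\pm1}(zS)\subset\gamma^{\pm1}(z)S^\ell$ for all $z\in U$.
\end{enumerate}
\end{defin}

Rewritings form a group, which maps homomorphically to $\comm(U)$ by restriction to $W$. We use two kinds of rewritings.

The first kind are automorphisms. Every permutation of $I$ defines a rewriting. If $s\in\aut(F(\N))$ and $R\subset\N$, we denote by $s_R$ the automorphism of $F$ that acts as $s$ on each row with index in $R$ and fixes the other letters. It is a rewriting when $s$ is a permutation, and when $s$ is one of the following, where $a_0,a_1,\ldots$ is the basis of $F(\N)$:
\[\nu\colon a_0\mapsto a_0a_1,\qquad\iota\colon a_0\mapsto a_0^{-1},\qquad c\colon a_j\mapsto a_0a_ja_0^{-1}\quad(j\ge1).\]

The second kind are conditional permutations. Let $\alpha$ be a permutation of $I$, and let $\varphi\colon U\to\Ftwo$ be continuous. We say that $\varphi$ \emph{ignores} a set of letters if it factors through the retraction that kills them; it always ignores all but finitely many letters. Suppose that $\varphi$ ignores the support of $\alpha$. Define $\alpha[\varphi]\colon F\to F$ on a word $b_1^{\pm1}\cdots b_n^{\pm1}$ by replacing $b_i$ with $\alpha(b_i)$ whenever $\varphi$ takes the value $1$ on the prefix of length $i-1$. This rule is compatible with cancellation.

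Let $W$ be an open normal subgroup that contains the support of $\alpha$ and on whose cosets $\varphi$ is constant. Then $\alpha[\varphi]$ satisfies \ref{R1} on $F$, and it permutes a Schreier basis of $W\cap F$. So it extends to a rewriting, with $\ell=1$. For a clopen set $C$ we write $\alpha[C]=\alpha[1_C]$.

The following rules are immediate from the definition. We have $(\alpha\beta)[\varphi]=\alpha[\varphi]\beta[\varphi]$, and $\alpha[\varphi]\alpha[\psi]=\alpha[\varphi+\psi]$ if $\alpha^2=1$. For a permutation $\sigma$ we have $\sigma\alpha[\varphi]\sigma^{-1}=(\sigma\alpha\sigma^{-1})[\varphi\circ\sigma^{-1}]$. Moreover
\begin{equation}\label{e-conj}
\gamma^{-1}\alpha[\varphi]\gamma=\alpha[\varphi\circ\gamma]
\end{equation}
in each of two cases:
\begin{itemize}
\item $\gamma$ is an automorphism that fixes the support of $\alpha$ pointwise and preserves the subgroup generated by the other letters;
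\item $\gamma=\beta[\psi]$, where $\alpha$ and $\beta$ have disjoint supports and $\psi$ ignores both.
\end{itemize}

Fix a countable group $\Lambda$. Let $J\subset\N$ be the set of even numbers, and let $\Pi(J)$ be the group of its computable permutations. Choose a finitely generated Kazhdan group $K$ containing $\Pi(J)\times\Lambda$. Let $Y$ be the disjoint union of the induced $K$-set $K\times_{\Pi(J)}J$ and a free orbit. It contains $J$ as a $\Pi(J)$-invariant subset with countably infinite complement. We identify $Y$ with $\N$ by a bijection that is the identity on $J$. Thus $K$ is a group of permutations of $\N$, and every element of $\Pi(J)$ is the restriction of an element of $K$ that preserves $J$.

Let $\Sigma$ consist of a finite generating set of $K$ together with $\nu,\iota,c$. Let $\omega$ be the involution of $\N$ that exchanges $2j$ and $2j+1$ for all $j$. Let $x$ be the letter $(0,0)$, and let $R_0$ be the set of odd numbers.

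\begin{defin}
We set $Q=\langle\Pi,\ s_R\colon s\in\Sigma,\ R\subset\N\text{ a block}\rangle$, and
\[\Gamma=\langle Q,\tau\rangle,\qquad\text{where }\tau=\omega_{R_0}[\chi_x].\]
\end{defin}

A permutation of $\N$ will also be viewed as a permutation of the rows, and computable ones lie in $\Pi$. In particular, for a fixed $s$ the elements $s_R$, with $R$ a block, are all conjugate under $\Pi$.

\begin{lem}\label{l-Q}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{Q1} Let $B_0=\{0\}\times J$. There is $\theta\in\Pi$ such that every element of $\Pi_{B_0}$ has the form $k_J\theta k_J^{-1}\theta^{-1}$ with $k\in K$.
\item\label{Q2} The group $Q$ contains $\aut(F(I_0))$ for every finite $I_0\subset I$. For every finite $\Omega\subset\N$, it contains $\aut(F(\Omega))$ acting simultaneously on all the sets $\Omega\times\{j\}$.
\item\label{Q3} Let $B$ be a block and let $u$ be a word in letters outside $B$. Then $Q$ contains the automorphism $c_{B,u}$ that maps each $b\in B$ to $ubu^{-1}$ and fixes the other letters. In particular $Q$ contains the inner automorphisms of $F$.
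\end{enumerate}
\end{lem}

\begin{proof}
\ref{Q1} Choose $\theta\in\Pi$ that maps $(n,j)$ to $(n+2,j)$ on $J\times J$ and is the identity on $J\times(\N\setminus J)$. If $k\in K$ preserves $J$, then $\theta k_J\theta^{-1}$ agrees with $k_J$ outside $B_0$ and is trivial on $B_0$.

\ref{Q2} We have $s_{\{0\}}=s_Js_{J\setminus\{0\}}^{-1}\in Q$ for all $s\in\Sigma$. The Nielsen generators of $\aut(F(I_0))$ are permutations or $\Pi$-conjugates of $\nu_{\{0\}}$ and $\iota_{\{0\}}$. Those of $\aut(F(\Omega))$, acting as stated, are permutations or $\Pi$-conjugates of $\nu_J$ and $\iota_J$.

\ref{Q3} If $u$ is a letter, $c_{B,u}$ is a $\Pi$-conjugate of $c_{\{0\}}$. The general case follows by taking products. Conjugation by a letter $a$ is $c_{B,a}c_{B',a}$, where $B$ and $B'$ are blocks that partition $I\setminus\{a\}$.
\end{proof}

By \ref{Q2}, the group $Q$ acts transitively on the non-zero continuous homomorphisms $U\to\Ftwo$. The next lemma shows that the single generator $\tau$ produces conditional permutations of arbitrary depth.

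\begin{lem}\label{l-all}
The group $\Gamma$ contains $\alpha[\varphi]$ for every continuous $\varphi\colon U\to\Ftwo$ and every block involution $\alpha$ whose support is ignored by $\varphi$.
\end{lem}

\begin{proof}
For a given $\varphi$, all the elements $\alpha[\varphi]$ in the statement are conjugate under $\Pi$. Let $\mathcal F$ be the set of functions $\varphi$ for which they lie in $\Gamma$. This is a vector space containing the constants and all the $\chi_b$. By \eqref{e-conj}, it is stable under precomposition with the groups $\aut(F(I_0))$, $I_0$ finite. It is also stable under precomposition with $(b\,b')[\psi]$, when $\psi\in\mathcal F$ ignores $b$ and $b'$. Indeed this element lies in $\Gamma$, since $(b\,b')$ is a product of two block involutions whose supports are ignored by $\psi$.

For a letter $a$ and $u\in F$, let $(\int\varphi\,da)(u)$ be the sum of $\varphi(z)$ over the edges $(z,za)$ crossed by the path from $1$ to $u$ in the Cayley tree. Let $\varphi\in\mathcal F$, and choose distinct letters $b,b'\neq a$ ignored by $\varphi$. We have
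\[\chi_b\circ(b\,b')[\varphi]=\chi_b+\psi,\qquad\text{where }\psi=\textstyle\int\varphi\,db+\int\varphi\,db',\]
so $\psi\in\mathcal F$. Precomposing $\psi$ with the automorphism $a\mapsto ba$ gives $\psi+\int\varphi\,da$. Hence $\int\varphi\,da\in\mathcal F$. Since $m_{a_1\cdots a_na}=\int m_{a_1\cdots a_n}\,da$, all Magnus coefficients lie in $\mathcal F$.
\end{proof}

\subsection{Property (T)}

\begin{thm}\label{thm-T}
The discrete group $\Gamma$ has property (T).
\end{thm}

\begin{proof}
Let $B_1,B_2$ be as in Lemma \ref{l-two-blocks}. Consider the finite set consisting of the $s_J$ for $s\in\Sigma$, the elements $\tau$ and $\theta$, and two elements of $\Pi$ that map $B_0$ onto $B_1$ and onto $B_2$. Let $\xi$ be a unit vector in a unitary representation of $\Gamma$, moved by at most $\varepsilon$ by each of these elements. We will find a $\Gamma$-fixed vector at distance $O(\varepsilon)$ from $\xi$, with a constant independent of the representation. We keep the notation $P$ and $T_\gamma$ of Section \ref{s:tools}.

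\emph{Step 1: the group $\Pi$.} Since $K$ has (T), all the elements $k_J$, $k\in K$, move $\xi$ by $O(\varepsilon)$. By Lemma \ref{l-Q}\ref{Q1} the same holds for $\Pi_{B_0}$, and hence for $\Pi_{B_1}$ and $\Pi_{B_2}$. By Lemma \ref{l-two-blocks}, the vector $\xi_1=P\xi$ is $O(\varepsilon)$-close to $\xi$.

\emph{Step 2: the group $Q$.} For $s\in\Sigma$ and a block $R\subset\N$, the element $s_R$ is carried by $R\times\N$, and the operator $T_s:=T_{s_R}$ does not depend on $R$. Let $R,R'$ be blocks that are apart. Then $s_Rs_{R'}=s_{R\cup R'}$, and $s_R$ commutes with $t_{R'}$ for all $t\in\Sigma$. By Lemma \ref{l-mult} we get $T_s^2=T_s$ and $T_sT_t=T_tT_s$. An idempotent contraction is an orthogonal projection, so the $T_s$ are commuting orthogonal projections. The vector $\xi_2=\prod_{s\in\Sigma}T_s\,\xi_1$ is therefore fixed by $Q$, and
\[\|\xi_1-\xi_2\|\le\sum_{s\in\Sigma}\|\xi_1-T_s\xi_1\|\le\sum_{s\in\Sigma}\|\xi_1-s_J\xi_1\|=O(\varepsilon).\]

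\emph{Step 3: the element $\tau$.} Let $\delta=\|\tau\xi_2-\xi_2\|=O(\varepsilon)$. Fix $n$, choose disjoint blocks $R_1,\ldots,R_n\subset R_0$, and set
\[\tau_{ij}=\omega_{R_j}[\chi_{(0,i)}]\qquad(1\le i,j\le n).\]
Each $\tau_{ii}$ is a $\Pi$-conjugate of $\tau$, and is carried by $\{(0,i)\}\cup(R_i\times\N)$. Lemma \ref{l-mult} gives by induction
\begin{equation}\label{e-power}
T_\tau^n=P\,\tau_{11}\tau_{22}\cdots\tau_{nn}\,P.
\end{equation}

The $\tau_{ij}$ are commuting involutions. Let $Z$ be the finite group they generate, and let $P_Z$ be the projection onto the $Z$-fixed vectors. For $a,b\in\Ftwo^n$ put
\[\tau_{a,b}=\prod_{i,j}\tau_{ij}^{a_ib_j}=\omega_R[\chi],\qquad\text{where } R=\bigcup_{b_j=1}R_j\text{ and }\chi=\sum_ia_i\chi_{(0,i)}.\]
This element is trivial, or it is conjugate to $\tau$ by a permutation of the rows and an automorphism involving finitely many letters of row $0$. Since $\xi_2$ is fixed by $Q$, we have $\|\tau_{a,b}\xi_2-\xi_2\|\le\delta$ for all $a,b$.

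A non-trivial character of $Z$ defines a non-zero bilinear form in $(a,b)$. So it takes the value $-1$ on $\tau_{a,b}$ for at least a quarter of the pairs $(a,b)$. Decomposing $\xi_2$ along the characters of $Z$, we obtain
\[\|\xi_2-P_Z\xi_2\|^2\le4^{-n}\sum_{a,b}\|\tau_{a,b}\xi_2-\xi_2\|^2\le\delta^2.\]
Every element of $Z$ thus moves $\xi_2$ by at most $2\delta$. By \eqref{e-power}, $\|T_\tau^n\xi_2-\xi_2\|\le2\delta$ for all $n$. By the mean ergodic theorem, the Ces\`aro averages of $T_\tau^n\xi_2$ converge to a vector $\xi_3$ with $T_\tau\xi_3=\xi_3$ and $\|\xi_3-\xi_2\|\le2\delta$.

Finally let $R=J\setminus\{0\}$. The elements $\tau$ and $s_R$ commute, and they are carried by blocks that are apart. So $T_\tau$ commutes with every $T_s$, and $T_s\xi_3=\xi_3$ for all $s\in\Sigma$. Hence $\xi_3$ is fixed by $\Gamma$.
\end{proof}

\subsection{The locally compact group}

\begin{defin}
We denote by $G$ the subgroup of $\comm(U)$ generated by $U$ and the image of $\Gamma$.
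\end{defin}

We use the same names for elements of $\Gamma$ and for their images in $G$. The inner automorphism by $u\in F$ has image $u\in U$. So by Lemma \ref{l-Q}\ref{Q3} the image of $\Gamma$ is dense in $G$, and $G=U\Gamma$. In particular $G$ is second countable, and it has property (T) by Theorem \ref{thm-T}.

For $1\ne k\in K$, the element $k_J$ normalises $U$ and acts non-trivially on its abelianisation. So $k\mapsto k_J$ embeds $K$ in $\nor(U)/U$, and embeds $K$, hence $\Lambda$, as a discrete subgroup of $G$. It remains to prove parts \ref{i-irs} and \ref{i-urs} of Theorem \ref{thm-intro}.

\section{Invariant random subgroups and confined subgroups}\label{s:free}

Let $V=\ker\chi_x$. It is normalised by every automorphism in $Q$ that preserves $\chi_x$, and in particular by the permutations of the rows that fix row $0$.

\subsection{Displacement}

Let $W_1$ be an open normal subgroup of $U$ and let $C$ be a coset of $W_1$. Let $R\subset\N$ be such that all letters of $R\times\N$ lie in $W_1$. A transposition of two rows is a block involution. So by Lemma \ref{l-all}, the map $\sigma\mapsto\sigma[C]$ is a homomorphism $\sym(R)\to\Gamma$.

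\begin{prop}\label{p-displace}
Let $X\subset G\setminus\{1\}$ be compact. There are open normal subgroups $W\le W_1$ of $U$, with $W\le V$, and a cofinite set $R\subset\N$ with $R\times\N\subset W$, such that the following holds. For every $h\in X$ there is a coset $C$ of $W_1$ such that the groups $A=\sym(R)[C]$ and $h^{-1}Ah$ normalise $W$ and commute with each other modulo $W$.
\end{prop}

\begin{proof}
Choose a finite set $\Phi\subset\Gamma$ with $X\subset U\Phi$. If $h=u\gamma\in X$ with $u\in U$ and $\gamma\in\Phi$, we call the homeomorphism $f\colon z\mapsto u\gamma(z)$ of $U$ a \emph{lift} of $h$. The lifts form a compact family, and they all satisfy \ref{R2} with the same $\ell$. There is an open subgroup $W_0$ such that $f(wz)=hwh^{-1}f(z)$ for all lifts, all $w\in W_0$ and all $z\in U$.

\emph{Choice of $W_1$, $W$ and $R$.} Suppose that some lift satisfies $f(y)\in yS^{2\ell^2}$ for all $y\in U$. Since $S^{2\ell^2}$ is countable, Baire's theorem shows that $y^{-1}f(y)$ is constant on a non-empty open set. Then $h$ centralises an open subgroup, so $h=1$, which is excluded. Hence for every lift there is $z$ with $z\notin f^{-1}(z)S^{2\ell^2}$. By compactness, there is an open normal subgroup $W_1$ such that for every lift $f$, some coset $C$ of $W_1$ satisfies
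\begin{equation}\label{e-far}
C\cap f^{-1}(C)S^{2\ell^2}=\varnothing.
\end{equation}
Choose an open normal subgroup $W\le W_0\cap W_1\cap V$ such that $hWh^{-1}\le W_1$ for all $h\in X$. There are only finitely many subgroups $hWh^{-1}$ with $h\in X$. So there is a cofinite set $R$ such that the closed normal closure $D$ of $R\times\N$ in $U$ lies in $W$ and in all of them.

Fix $h$, $f$ and $C$ satisfying \eqref{e-far}, and let $a=\sigma[C]$ and $a'=\sigma'[C]$ be elements of $A$. We have $a(z)\in Dz$ for all $z\in U$, and $a$ restricts to an automorphism of $W_1$. So $a$ preserves $W$ and $hWh^{-1}$, and both $a$ and $h^{-1}ah$ normalise $W$. The homeomorphism $e=f^{-1}af$ represents $h^{-1}ah$. It satisfies $e(z)\in Wz$, and $e(wz)=w'e(z)$ for $w\in W$, where $w'\in W$ is the conjugate of $w$ by $h^{-1}ah$.

\emph{Where $e$ acts.} For a map $g\colon U\to U$, a point $z\in U$ and $b\in S$, write $\partial g(z,b)=g(z)^{-1}g(zb)$. Then $\partial e(z,b)$ lies in $S^{\ell^2}$ and depends only on $b$ and $Wz$. Also $\partial a'(z,b)$ is $\sigma'(b)$ if $z\in C$, and $b$ otherwise. Let $E=\{z\colon f(z)S^\ell\cap C\ne\varnothing\}$.
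\begin{itemize}
\item If $z\notin E$, the path from $f(z)$ labelled by $\partial f(z,b)$ avoids $C$. So $a$ multiplies its two endpoints on the left by the same element of $D$, and it follows that $\partial e(z,b)=b$.
\item If $z\in E$, then $z\in f^{-1}(C)S^{\ell^2}$. By \eqref{e-far}, the set $zS^{\ell^2}$ avoids $C$, and hence so does $e(z)S^{\ell^2}$. In particular $E\cap C=\varnothing$.
\end{itemize}

\emph{Commutation.} Since $a'(z)\in Wz$, we have $\partial(ea')(z,b)=\partial e(z,\partial a'(z,b))$. This is $\sigma'(b)$ if $z\in C$, and $\partial e(z,b)$ otherwise. On the other hand, $\partial(a'e)(z,b)$ is the label of the image under $a'$ of the path from $e(z)$ labelled by $\partial e(z,b)$. There are three cases.
\begin{itemize}
\item If $z\in C$, this path is a single edge starting in $C$, and we get $\sigma'(b)$.
\item If $z\notin C\cup E$, it is a single edge starting outside $C$, and we get $b=\partial e(z,b)$.
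\item If $z\in E$, it avoids $C$, and we get $\partial e(z,b)$.
\end{itemize}
So $\partial(ea')=\partial(a'e)$. Both $ea'$ and $a'e$ send $1$ into $W$. Therefore they differ by a left translation by an element of $W$, first on $F$ and then on $U$ by density. This proves that $h^{-1}ah$ and $a'$ commute modulo $W$.
\end{proof}

Partial conjugations allow us to move from one coset of $W_1$ to another. In the setting of the proposition, every coset of $W_1$ contains a word $u$ in letters outside $R\times\N$. Let $R'\subset R$ be a non-empty finite set or a block, and let $g=c_{R'\times\N,u}$. Then $g(z)\in Dz$ for all $z$, so $g$ normalises $W$. Since $g$ replaces a letter $b\in R'\times\N$ read at $z$ by $ubu^{-1}$, in which $b$ is read at $g(z)u$, we have
\begin{equation}\label{e-move}
g\,\sigma[C]\,g^{-1}=\begin{cases}\sigma[Cu]&\text{if }\sigma\in\sym(R'),\\ \sigma[C]&\text{if }\sigma\in\sym(R\setminus R').\end{cases}
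\end{equation}
Note also that $\sigma$ is the product of the elements $\sigma[C]$ over all cosets $C$ of $W_1$.

\subsection{A criterion for being the whole group}

\begin{prop}\label{p-criterion}
Let $\sigma$ be a block involution that fixes $x$. If every conjugate of a closed subgroup $H\le G$ meets $\sigma V$, then $H=G$.
\end{prop}

\begin{proof}
Let $\H$ be the conjugacy class of $H$, and let $M=\bigcap_{H'\in\H}H'_V$. This is a normal subgroup of $\nor(V)$. It contains $\sigma$, and hence all block involutions that fix $x$.

Let $B$ be a block not containing $x$. Split it into two blocks $B',B''$, and choose a block $B^*$ apart from $B\cup\{x\}$. Each of $B,B',B''$ is exchanged with $B^*$ by a block involution that fixes $x$. So $c_{B,x}$, $c_{B',x}$ and $c_{B'',x}$ are equal modulo $M$. Since $c_{B,x}=c_{B',x}c_{B'',x}$, we get $c_{B,x}\in M$. The element $x\in U$ is a product of two such elements, so $x\in M$.

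Thus $H'\cap U\not\subset V$ for every $H'\in\H$. All open subgroups of index $2$ in $U$ are conjugate to $V$ under $Q$. So $H'\cap U$ lies in none of them, and $U\le H'$.

The normal subgroup $N=\bigcap\H$ of $G$ therefore contains $U$ and $\sigma$, and hence all block involutions. Exchanging two blocks of rows that are apart is a block involution. So the argument used for $c_{B,x}$ applies to $s_R=s_{R'}s_{R''}$ and to $\omega_R[\chi_x]=\omega_{R'}[\chi_x]\,\omega_{R''}[\chi_x]$, where $R=R'\sqcup R''$ and, in the second case, all the blocks used avoid $0$. It shows that $N$ contains $\tau$ and all the $s_R$ with $s\in\Sigma$. By Lemma \ref{l-Q}\ref{Q1} it contains $\Pi_{B_0}$, and by Lemma \ref{l-two-blocks} it contains $\Pi$. So $N=G$.
\end{proof}

\subsection{Invariant random subgroups}

\begin{proof}[Proof of Theorem \ref{thm-intro}\ref{i-irs}]
Let $\mu$ be an IRS. By conditioning, we may assume that $H\neq\{1\}$ almost surely. We claim that almost surely
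\begin{equation}\label{e-claim}
\alt(\N\setminus\{0\})\subset H_V.
\end{equation}
The set $G\setminus\{1\}$ is $\sigma$-compact. So it is enough to fix a compact $X\subset G\setminus\{1\}$, to take $W,W_1,R$ as in Proposition \ref{p-displace}, and to prove \eqref{e-claim} almost surely on each event $\mathcal E=\{H\colon H\cap hW\ne\varnothing\}$ with $h\in X$. Let $C$ be the coset associated with $h$.

Let $k\ge1$, and let $\Omega\subset R$ be finite with $|\Omega|\ge m(k)$. Let $d(H)$ be the proportion of elements $a\in\alt(\Omega)[C]$ such that $H$ meets $aha^{-1}W$, that is, such that $H\in a\mathcal E$. The function $d$ is invariant under $\alt(\Omega)[C]$, so
\[\mu(\mathcal E\cap\{d<1/k\})=\int_{\{d<1/k\}}d\;d\mu\le1/k.\]
By Lemma \ref{l-count}, $H_W$ contains $\alt(\Omega)[C]$ whenever $d(H)\ge1/k$. Letting $k\to\infty$ and $\Omega$ increase to $R$, we see that $\alt(R)[C]\subset H_W$ almost surely on $\mathcal E$.

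Split $R$ into two blocks $R',R''$. Let $Cu$ be any coset of $W_1$, and let $g$ be as in \eqref{e-move}. Almost surely on $\mathcal E$, the group $H_W$ contains $\alt(R'')[C]=g\alt(R'')[C]g^{-1}$. By Lemma \ref{l-exchange} it contains $g\alt(R)[C]g^{-1}$, and so it contains $\alt(R')[Cu]$. By Lemma \ref{l-exchange} again, it contains $\alt(R)[Cu]$. Taking products over all cosets gives $\alt(R)\subset H_W$. Since $W\le V$, we get $\alt(R)\subset H_V$, and a last application of Lemma \ref{l-exchange} proves \eqref{e-claim}.

Let $\sigma$ be the permutation $(1\,2)(3\,4)$ of the rows. By \eqref{e-claim}, almost every $H$ meets $\sigma V$. The coset $\sigma V$ has only countably many conjugates in $G$. So for almost every $H$, all conjugates of $H$ meet $\sigma V$. Proposition \ref{p-criterion} gives $\mu=\delta_G$.
\end{proof}

\subsection{Confined subgroups}

\begin{proof}[Proof of Theorem \ref{thm-intro}\ref{i-urs}]
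Let $\H$ be the conjugacy class of a confined subgroup, and let $X\subset G\setminus\{1\}$ be a compact set that meets every $H\in\H$. Take $W,W_1,R$ as in Proposition \ref{p-displace}. Choose $h_1,\ldots,h_k\in X$ with $X\subset\bigcup h_iW$, and let $C_1,\ldots,C_k$ be the associated cosets. Set $m=m(k)$ and $s=k\,[U:W_1]$. Fix a finite set $\Omega\subset R$ with $|\Omega|\ge\max(km,10s+10)$.

Let $\Omega_1,\ldots,\Omega_k\subset\Omega$ be disjoint sets of size $m$. The groups $A_i=\alt(\Omega_i)[C_i]$ commute with each other. Let $H\in\H$. For each $a\in\prod A_j$, the conjugate $a^{-1}Ha$ meets some $h_iW$. So there is an index $i$ that occurs for a proportion at least $1/k$ of all the elements $a$. It then occurs for a proportion at least $1/k$ of some coset $a'A_i$, with $a'\in\prod_{j\ne i}A_j$. Lemma \ref{l-count} gives $A_i\subset(a'^{-1}Ha')_W$. Since $a'$ centralises $A_i$, we get $A_i\subset H_W$.

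Now let $C$ be any coset of $W_1$. By \eqref{e-move}, a single element of $\nor(W)$ conjugates each $A_i$ onto $\alt(\Omega_i)[C]$. As $\H$ is invariant, we have proved the following:
\begin{equation}\label{e-some}
\text{for all $H\in\H$, all $C$ and all $\Omega_1,\ldots,\Omega_k$, some $\alt(\Omega_i)[C]$ lies in $H_W$.}
\end{equation}

Fix $H$ and $C$. The maximal subsets $\Omega'\subset\Omega$ of size at least $3$ with $\alt(\Omega')[C]\subset H_W$ are pairwise disjoint. Together with the remaining singletons they partition $\Omega$. If every part missed at least $k$ points of $\Omega$, we could find $k$ disjoint pairs, each meeting two parts. Extending them to disjoint sets $\Omega_i$ of size $m$ would contradict \eqref{e-some}. So some part misses fewer than $k$ points. Doing this for every coset $C$ and taking products, we find $\Delta\subset\Omega$ with $|\Delta|\le s$ and $\alt(\Omega\setminus\Delta)\subset H_W$. Hence $\alt(\Omega\setminus\Delta)\subset H_V$.

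Since $0\notin\Omega$, Lemma \ref{l-Q}\ref{Q2} gives a homomorphism $\aut(F(\Omega))\to\nor(V)$. The preimages of the groups $H_V$, $H\in\H$, form a conjugation-invariant family of subgroups, each containing some $\alt(\Omega\setminus\Delta)$ with $|\Delta|\le s$. By Lemma \ref{l-nielsen} they all contain $\alt(\Omega)$. So if $\sigma$ is a product of two disjoint transpositions of rows in $\Omega$, every $H\in\H$ meets $\sigma V$. Proposition \ref{p-criterion} shows that $\H=\{G\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro}]
The group $G$ is compactly generated because it has (T). It is topologically simple because closed normal subgroups give IRS's. It is not compact, since it contains the infinite discrete subgroup $K$. So $G\in\mathscr{S}$.

A closed subgroup of finite covolume is non-trivial and gives an IRS supported on its conjugates, so it equals $G$. By property (T), a closed co-amenable subgroup has finite covolume. A closed cocompact subgroup is non-trivial and has a closed conjugacy class, so it is confined and equals $G$.

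Finally, $G$ has countably many compact open subgroups $W$, and each group $\nor(W)/W$ is countable. So, up to isomorphism, only countably many finitely generated groups embed in one of these quotients. The group $\Lambda$ embeds in $\nor(U)/U$, and there are $2^{\aleph_0}$ finitely generated groups up to isomorphism. Hence there are $2^{\aleph_0}$ isomorphism classes of groups $G$.
\end{proof}

\end{document}
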